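\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\deq}{\mathrel{\mathop:}=}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\ev}[1]{\langle #1 \rangle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}

\begin{document}

\title{Fast Scrambling by a Time-Independent Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
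\maketitle

\begin{abstract}
We study the Heisenberg evolution of few-body operators in the Sachdev-Ye-Kitaev model with $N$ fermions and a fixed, sufficiently large interaction order $q$. We prove that any fixed product of fermion operators spreads over about half of all fermions, with probability tending to one, in a time of order $\log N$. This time is determined up to a factor that tends to one for large $q$. The proof combines a positive commutator estimate with an Egorov-type result for four collective observables. As an application we show that this time-independent few-body Hamiltonian realizes the Hayden-Preskill mirror: after a logarithmic time, a message can be recovered from a bounded number of output qubits.
\end{abstract}

\section{Introduction}

This paper is about the speed at which an isolated quantum system can spread local information. Hayden and Preskill \cite{HP} observed that a well-scrambled system acts as a mirror: an observer who holds a purification of the system can recover a message thrown into it from a few output qubits. Sekino and Susskind \cite{SS} conjectured that, for $N$ degrees of freedom with few-body interactions, scrambling takes a time of order at least $\log N$, and that some Hamiltonians achieve this.

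Most rigorous work concerns the first half of the conjecture, that is, lower bounds on the scrambling time \cite{LSHOH,BGL,CL,Lucas,MLD}. Upper bounds are known for Brownian and random circuits \cite{LSHOH,BF}, where fresh randomness is supplied at every instant, and for an Ising model that scrambles in one basis only \cite{LSHOH}. Lashkari, Stanford, Hastings, Osborne and Hayden \cite{LSHOH} posed the problem of finding a \emph{time-independent} Hamiltonian that scrambles \emph{all} local information in logarithmic time. Here we solve this problem at infinite temperature, which is the setting of \cite{HP}.

Our example is the Sachdev-Ye-Kitaev (SYK) model \cite{SY,MS},
\begin{equation} \label{H}
H \;=\; \sigma \, i^{q/2} \sum_{j_1<\dots<j_q} g_{j_1 \dots j_q}\, \gamma_{j_1}\cdots\gamma_{j_q}\,, \qquad 4\sigma^2\binom{N-1}{q-1} = 1\,.
\end{equation}
The $\gamma_j$ are Majorana operators and the couplings are independent standard Gaussians. In these units the usual coupling constant \cite{MS} is $\cJ = \sqrt{q/2}$. Expand an evolved operator, say $\gamma_1(t)$, in monomials. The squared coefficients define a probability distribution for the length $\sn$ of the monomial, called the operator size \cite{RSS}. A random operator has $\sn \approx N/2$. With $t_* \deq (2\cJ)^{-1}\log N$ we prove, for $\epsilon>0$ small and $q \geq q_0(\epsilon)$ fixed, that with probability tending to one as $N \to \infty$
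\begin{equation} \label{informal}
\frac{\sn}{N} = o(1) \quad \text{at } t = (1-\epsilon)t_*\,, \qquad\qquad \frac{\sn}{N} = \frac12 + O(q^{-1/2}) \quad \text{at } t = (1+\epsilon)t_*\,.
\end{equation}
Such behaviour is predicted by formal large-$N$ calculations \cite{MS,RSS,GKZ}. The closest rigorous results we know are those of Lucas \cite{Lucas} and, at positive temperature, of Ma, Li and Deng \cite{MLD}. They show that the model does not scramble \emph{before} a time of order $\log N$. For the second statement in \eqref{informal} one has to show that operators do grow, and also that they do not shrink again once their size is of order $N$.

Our separation of tree and loop terms follows the work of Fr\"ohlich, Knowles and Lenzmann \cite{FKL} on classical limits of spin systems. There, observables are graded by their degree, and a commutator with the Hamiltonian costs one power of the degree, uniformly in the size of the system. Loop terms and reorderings are of lower order, and what remains is a classical dynamics. We work with observables on the \emph{space of operators}, with the degree in the couplings $g$ as the grading. As long as $\sn \ll N$, the terms without loops have a definite sign and force growth. When $\sn$ approaches $N$, four collective observables follow a perturbed classical flow. This flow has a trapping region, which keeps large operators large.

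Several other ingredients are borrowed. The relation between degree and size is from the tree picture of \cite{RSS}. The twisted bosons $a_I$ below, and the use of the spectrum of their commutation matrix, appear in work of Basu, Kothari and Midha \cite{BKM} on the ground state energy. Commutators of the size with the Hamiltonian were studied in \cite{LMZ}, and our classical equations are a form of the large-$q$ Liouville equation of \cite{MS}. Positive commutators are used in the manner of \cite{Mourre,HSS}.

We should say what is not proved. The order $q$ does not depend on $N$, but it must be large, and $q=4$ is not covered. We do not remove the term $O(q^{-1/2})$ in \eqref{informal}. Nor do we treat the pure initial states that are also considered in \cite{LSHOH}.

The plan is the following. Sect.~\ref{sec:dilute} introduces the grading and treats the regime $\sn \ll N$; its outcome is Theorem \ref{thm:dilute}. Sect.~\ref{sec:dense} derives the classical equations and follows the operator until it fills the system. The main result is Theorem \ref{thm:main}, and the recovery of messages is the subject of Theorem \ref{thm:mirror}.

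\section{The Dilute Regime} \label{sec:dilute}

\subsection{A system of randomly interacting fermions}
Let $q \geq 4$ and $N$ be even, and let $\gamma_1,\dots,\gamma_N$ be self-adjoint operators on $\C^{2^{N/2}}$ with $\{\gamma_j,\gamma_k\} = 2\delta_{jk}$. The ordered products $\gamma_S$, $S \subset \{1,\dots,N\}$, are orthonormal for the normalized trace $\tr$. The letters $I,I'$ always denote sets with $q$ elements. The operators $h_I \deq i^{q/2}\gamma_I$ are self-adjoint and unitary, and
\[
h_I\gamma_S = (-1)^{\abs{I\cap S}}\gamma_S h_I\,, \qquad H = \sigma\sum_I g_I h_I\,, \qquad 4\sigma^2\binom Nq = \frac Nq\,.
\]
For a matrix $W$ we write $W(t) \deq e^{itH}We^{-itH}$.

Let $\mathscr H$ be the Hilbert space of matrix-valued functions of $g$, with scalar product $\ev{W,W'} \deq \E\tr W^*W'$ and norm $\norm{\cdot}$. The supremum over $g$ of the matrix norm is denoted by $\norm{\cdot}_\infty$, so that $\norm{WW'} \leq \norm{W}\norm{W'}_\infty$. On $\mathscr H$ define $\zeta_j$ by $\zeta_j\gamma_S = -\gamma_S$ if $j \in S$ and $\zeta_j\gamma_S = \gamma_S$ otherwise. The \emph{size} is the operator $\sn \deq \sum_j (1-\zeta_j)/2$.

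We fix a nonempty set $S_0$ with $p$ elements and study the unit vector
\[
\psi(t) \deq \gamma_{S_0}(t) = e^{itL}\gamma_{S_0}\,, \qquad L \deq [H,\,\cdot\,]\,.
\]
For an operator $X$ on $\mathscr H$ we set $\ev{X}_t \deq \ev{\psi(t),X\psi(t)}$ and $\dot X \deq i[X,L]$, so that $\partial_t\ev{X}_t = \ev{\dot X}_t$. If $X$ is self-adjoint, $\PP_t(X \in \cdot)$ is its spectral distribution in $\psi(t)$. In particular, $\PP_t(\sn \in \cdot)$ is the disorder average of the size distribution. The model is invariant in law under $g \mapsto -g$ and under permutations of the fermions.

Constants $C$ may depend on $q$, $p$ and the parameter $\eta$ introduced below, but not on $N$ or $t$. Constants $C_0$ are absolute. We take $N$ large once these parameters are fixed, and write $\av_j$ for $N^{-1}\sum_j$.

\subsection{Degree and commutator estimates}
Let $b_I \deq \partial/\partial g_I$, so that $g_I = b_I+b_I^*$ and $[b_I,b_{I'}^*] = \delta_{II'}$. The \emph{degree} $\sm \deq \sum_I b_I^*b_I$ has the Hermite polynomials as eigenfunctions. Denote by $l_I$ and $r_I$ left and right multiplication by $h_I$, and set
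\[
a_I \deq b_I l_I\,, \qquad a \deq \sigma\sum_I a_I\,, \qquad \alpha_j \deq \sigma\sum_{I \ni j}a_I\,, \qquad \beta_j \deq 2\Bigl(\alpha_j - \frac qN a\Bigr)\,, \qquad \nu \deq \av_j \beta_j^*\beta_j\,.
\]
Note that $\av_j\alpha_j = qa/N$. A tilde means that $l_I$ is replaced by $r_I$. Then $L = L_+ + L_-$, where $L_- = a-\tilde a$ lowers the degree by one and $L_+ = L_-^*$. We shall need
\[
A \deq \dot\sm = i(L_+-L_-)\,, \qquad B \deq \dot A = 2[L_-,L_+]\,.
\]

Let $\mathscr K$ be the closed span of the vectors obtained by applying products of the $a_I^*$ to $\gamma_{S_0}$. Each such vector is a Hermite polynomial times a monomial $\gamma_S$. The space $\mathscr K$ is invariant under $\zeta_j$, $a_I$, $\tilde a_I$ and their adjoints, and $\sn \leq p+q\sm$ on $\mathscr K$. The Lie-Schwinger series $\sum_k (itL)^k\gamma_{S_0}/k!$ converges in $\mathscr H$, so $\psi(t) \in \mathscr K$. In this section all operators are restricted to $\mathscr K$.

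Put $\cN \deq \sm+1/q$ and $\omega \deq 1+\sm/N$. If $\Omega$ is a product of powers of $\cN$, $\omega$ and $N$, then $X = O(\Omega)$ means that $X$ changes $\sm$ by a bounded amount and $\norm{X\phi} \leq C\norm{\Omega\phi}$. By decomposing into eigenspaces of $\sm$ one sees that such bounds are stable under adjoints and products, and are equivalent to $\abs{\ev{\phi',X\phi}} \leq C\norm{\Omega^{1/2}\phi'}\norm{\Omega^{1/2}\phi}$. A symmetric $X = O(\cN)$ is essentially self-adjoint on the vectors of finite degree, by Nelson's commutator theorem \cite[Theorem X.37]{RS}.

Let $\Gamma_{II'}$ be $1$ if $\abs{I\cap I'}$ is odd and $0$ otherwise, and define
\[
K \deq \sigma^2\sum_{I,I'}\Gamma_{II'}\,a_{I'}^*a_I\,, \qquad V \deq \sigma^2\sum_I(l_I-r_I)^2 = 2\sigma^2\sum_I\Bigl(1-\prod_{j\in I}\zeta_j\Bigr)\,.
\]

\begin{lemma} \label{lem:comm}
We have
\begin{gather}
\dot a = i(V/2-2K)\,, \qquad \dot{\tilde a} = -i(V/2-2\tilde K)\,, \qquad B = 2V-4K-4\tilde K\,, \label{c1}
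\\
\sn - C\sn^2/N \leq V \leq \sn\,, \qquad \abs{\ev{\phi',L_+\phi}} \leq \norm{\sm^{1/2}\phi'}\,\norm{\sn^{1/2}\phi}\,, \label{c2}
\\
\pm 4K \leq q\sm\,, \qquad N\nu \leq \sm\,, \qquad 4K = N\nu + 4q^2a^*a/N + O(\cN/N)\,, \label{c3}
\\
\alpha_j = O(\omega^{1/2})\,, \qquad [L_\pm,B] = O(\cN\omega)\,, \label{c4}
\end{gather}
and the same bounds with tildes.
\end{lemma}

\begin{proof}
The identities \eqref{c1} follow by summing
\begin{equation} \label{twisted}
\begin{aligned}
[a_I,a_{I'}^*] &= \delta_{II'}-2\Gamma_{II'}a_{I'}^*a_I\,, &\qquad [a_I,a_{I'}] &= 2\Gamma_{II'}a_Ia_{I'}\,,\\
[\tilde a_I,a_{I'}^*] &= \delta_{II'}l_Ir_I\,, & [\tilde a_I,a_{I'}] &= 0\,.
\end{aligned}
\end{equation}
On $\gamma_S$, the operator $V$ equals $4\sigma^2$ times the number of $I$ for which $k = \abs{I\cap S}$ is odd. The indicator of odd $k$ lies between $k-k(k-1)$ and $k$, which gives the bounds on $V$. We also note that $V$ is a function of $\sn$ with Lipschitz constant $1$. The bound on $L_+$ is the Cauchy-Schwarz inequality for the sum over $I$.

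For any symmetric matrix $T$ we have $\pm\sum T_{II'}a_{I'}^*a_I \leq \norm{T}\sm$. The row sums of $4\sigma^2\Gamma$ are at most $q$. Write $\Gamma_{II'} = \abs{I\cap I'}+\Gamma'_{II'}$. The matrix $\Gamma'$ vanishes unless $\abs{I\cap I'} \geq 2$, so the absolute row sums of $\sigma^2\Gamma'$ are at most $C/N$. Hence $K = \sum_j\alpha_j^*\alpha_j+O(\cN/N)$, which is the last claim in \eqref{c3}. The incidence matrix $\iota_{jI} = 1(j\in I)$ satisfies $\iota\iota^T = \binom{N-2}{q-1} \leq (4\sigma^2)^{-1}$ on vectors with sum zero. This gives $N\nu \leq \sm$.

By \eqref{twisted},
\[
\{\alpha_j,\alpha_j^*\} = \frac14+2\sigma^2\sum_{I,I'\ni j}(1-\Gamma_{II'})\,a_{I'}^*a_I \;\leq\; \frac14+\frac{C\sm}N\,,
\]
because only pairs with $\abs{I\cap I'}\geq2$ contribute. Thus $\alpha_j = O(\omega^{1/2})$. It follows that
\[
\xi_I \deq \sigma\sum_{I'}\Gamma_{II'}a_{I'} = \sum_{j\in I}\alpha_j+\sigma\sum_{I'}\Gamma'_{II'}a_{I'} = O(\omega^{1/2})\,,
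\]
where the last sum is bounded by Cauchy-Schwarz. Moreover $\sigma^2\sum_I\xi_I^*\xi_I \leq C\sm$, since $\norm{\sigma^2\Gamma}\leq C$. Using \eqref{twisted} once more we find
\[
[L_-,K] = \sigma^2\sum_I(1-l_Ir_I)\,\xi_I-2\sigma\sum_Ia_I^*\xi_I\xi_I+2\sigma\sum_I\xi_I^*\xi_Ia_I\,.
\]
Apply Cauchy-Schwarz in $I$ to each sum. The first is $O(\cN)$, because $\sigma^2\sum_I(1-l_Ir_I)^2 = V$. The other two are $O(\cN\omega^{1/2})$, where the middle factor $\xi_I$ is bounded by $C\omega^{1/2}$. The same holds for $\tilde K$. Finally $[L_-,V] = O(\cN)$, since $L_- = O(\cN)$ changes $\sn$ by at most $q$. Taking adjoints completes the proof.
\end{proof}

If the interaction terms that build up $\psi(t)$ formed a tree, its size would be $p+(q-2)\sm$. Loops spoil this relation. A second obstruction to growth is the mode $a$, which is tied to the conserved energy. We measure both by
\[
D \deq p+(q-2)\sm-\sn\,, \qquad E \deq \frac{4q^2}N(a^*a+\tilde a^*\tilde a)\,, \qquad Q \deq \abs D+E+\frac{\cN^2}N\,.
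\]

\begin{lemma} \label{lem:apriori}
We have
\begin{equation} \label{positive}
B \geq 2(q-3)\,\cN-CQ\,, \qquad \pm i[Q,A] \leq CQ\,.
\end{equation}
Moreover, for $0\leq t\leq\log N$,
\begin{equation} \label{moments}
\norm{\cN\psi(t)} \leq Ce^{2\cJ t}\,, \qquad \ev Q_t \leq Ce^{4\cJ t}/N\,, \qquad \ev{2^{\sm}}_t \leq e^{Nt^2}\,.
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lem:comm} gives $B \geq 2\sn-2\sm-E-C\cN^2/N$. Inserting the definition of $D$ yields the first claim.

Split $L_+ = \sum_{k\text{ odd}}L_{+,k}$ according to the overlap $k = \abs{I\cap S}$ with the monomial $\gamma_S$ on which it acts. The term $L_{+,k}$ changes $D$ by $2k-2$, so the tree term $L_{+,1}$ commutes with $D$. For the loop terms $k\geq3$, the proof of \eqref{c2} applies with $\sn$ replaced by $4\sigma^2\binom{\sn}k\binom{N-\sn}{q-k} \leq C\sn^3/N^2$. Hence they are $O(\cN^2/N)$, and so is $[\abs D,L]$. Since $\dot a$ and $\dot{\tilde a}$ are $O(\cN)$, we get
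\begin{equation} \label{Qdot}
\pm i[\abs D+E,L] \;\leq\; E+C\cN^2/N\,.
\end{equation}
Therefore $\pm i[Q,L] \leq CQ$. Conjugation with $i^{\sm}$ fixes $Q$ and turns $L$ into $A$, which proves \eqref{positive}.

By Duhamel's formula, every $k$-th derivative of $\psi(t)$ in $g$ is bounded by $(2\sigma t)^k$. So the $k$-th factorial moment of $\sm$ is at most $(Nt^2)^k$, which gives the last bound in \eqref{moments}. Next, $B$ commutes with $\sm$ and $-2q\sm \leq B \leq 2p+2q\sm+C\cN/N$. The vector $e^{-itL}\sm\psi(t)$ vanishes at $t=0$, has a bounded first derivative there, and has second derivative $e^{-itL}B\psi(t)$. Thus
\[
\norm{\sm\psi(t)} \leq Ct+\int_0^t(t-u)\bigl(C+(2q+C/N)\norm{\sm\psi(u)}\bigr)\,du\,.
\]
As $2q = (2\cJ)^2$, the first bound follows. The second follows from it and \eqref{Qdot} by Gronwall's inequality.
\end{proof}

\subsection{A monotone observable}
The inequality \eqref{positive} shows that the mean degree grows. We need growth with probability close to one, and for this we use a bounded function of $A$. Let
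\[
w(x) \deq \int_1^\infty\arctan(x/v)\,v^{-2}\,dv\,,
\]
which increases from $-\pi/2$ to $\pi/2$.

\begin{lemma} \label{lem:mono}
There is a constant $s_*$ with the following property. Let $\theta(t)$ be a Lipschitz function with $\abs{\theta'}\leq1$ and $\theta^2\leq2q-8$, and let $s(t)\geq s_*$ satisfy $s' = \theta s$. For $x\in\R$ set $X_t \deq (A+\theta(t)\cN)/s(t)+x$. Then, uniformly in $x$,
\[
\frac d{dt}\ev{w(X_t)}_t \;\geq\; \frac1{Cs}\ev{(1+X_t^2)^{-1}}_t-\frac Cs\ev Q_t\,.
\]
\end{lemma}

\begin{proof}
Put $\Omega \deq \cN+\cN^2/N$. By \eqref{positive}, the total derivative of $X = X_t$ is
\[
X' \deq \partial_tX+i[X,L] = s^{-1}\bigl(B+(\theta'-\theta^2)\cN\bigr) \;\geq\; s^{-1}(\Omega-CQ)\,.
\]
By \eqref{c4}, $\abs{\ev{\phi',[X,X']\phi}} \leq Cs^{-2}\norm{\Omega^{1/2}\phi'}\norm{\Omega^{1/2}\phi}$.

Let $R_v \deq (X+iv)^{-1}$ with $\abs v\geq1$. If $s_*$ is large then $\pm i[\Omega,X] \leq \Omega$. Taking the imaginary part of $\ev{\Omega u,(X+iv)u}$ with $u = R_v\phi$, we obtain
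\begin{equation} \label{weight}
\norm{\Omega^{1/2}R_v\phi} \leq 2\abs v^{-1}\norm{\Omega^{1/2}\phi}\,.
\end{equation}
The same holds with $Q$ in place of $\Omega$. (The argument, applied first to bounded truncations of a fixed power of $\cN$, shows that $R_v$ preserves the domains needed here.)

We have $\arctan(X/v) = \re\int_v^\infty R_u\,du$. The total derivative of $R_u$ is
\[
-R_uX'R_u = -R_u^2X'-R_u^2[X,X']R_u\,,
\]
and $\int_v^\infty R_u^2\,du = -iR_v$. Hence the total derivative of $\arctan(X/v)$ equals
\[
vR_vX'R_v^*+\frac i2R_v[X',X]R_v^*-\re\int_v^\infty R_u^2[X,X']R_u\,du\,.
\]
Set $P(v) \deq \norm{\Omega^{1/2}R_v^*\psi(t)}^2$. Using \eqref{weight} and $R_u = (1-2iuR_u)R_u^*$ we find
\[
\frac d{dt}\ev{\arctan(X/v)}_t \;\geq\; \frac vsP(v)-\frac C{sv}\ev Q_t-\frac C{s^2}\Bigl(P(v)+\int_v^\infty P(u)\frac{du}u\Bigr)\,.
\]
Integrate against $v^{-2}dv$ over $v\geq1$. For large $s_*$, the last term is absorbed by half of the first. The claim follows because $\Omega\geq1/q$.
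\end{proof}

\subsection{Dynamics in the dilute regime}
We can now show that, shortly before $t_*$, almost all of $\psi(t)$ is large and still growing.

\begin{theorem} \label{thm:dilute}
Let $0<\eta<1/100$ and $t_1 \deq (1-3\eta)t_*$. If $q$ is large enough, depending only on $\eta$, then
\[
\lim_{N\to\infty}\PP_{t_1}\bigl(A-\cJ\sm\geq N^{1-4\eta}\bigr) = 1\,.
\]
\end{theorem}

\begin{proof}
Let $\delta>0$. We first apply Lemma \ref{lem:mono} with $\theta = 0$ and $s = s_*$. Since $\norm{A\psi(0)}\leq C$, we may choose $x_0$ with $w(x_0) \geq \pi/2-\delta$ and $\ev{w(A/s_*+x_0)}_0 \geq \pi/2-\delta$. On bounded time intervals $\ev Q_t = O(1/N)$, so on such intervals
\[
\PP_t(A/s_*+x_0\leq0) \leq C_0\delta+o(1)\,.
\]
As $w$ is bounded, the lemma also shows that $\int_0^{T_0}\PP_t(\abs{A/s_*+x_0}\leq3x_0)\,dt \leq C(1+x_0^2)+o(1)$ for every fixed $T_0$. Hence there is a time $t_0$, bounded uniformly in $N$, with $\PP_{t_0}(A/s_*\geq2x_0) \geq 1-C_0\delta$. In particular
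\[
\ev{w(A/s_*-x_0)}_{t_0} \geq \pi/2-C_0\delta\,.
\]

Next we apply the lemma on $[t_0,t_1]$ with $x = -x_0$ and $s(t_0) = s_*$. Let $\theta$ rise with slope $1$ from $0$ to $\lambda \deq 2(1-\eta)\cJ$, stay there, and then fall with slope $-1$ so as to reach $-\cJ$ at time $t_1$. This is allowed if $\lambda^2\leq2q-8$, which holds for large $q$. Up to constants depending on $\delta$, $s(t)$ is comparable to $e^{\lambda t}$. By \eqref{moments},
\[
\int_{t_0}^{t_1}\frac{\ev Q_t}{s(t)}\,dt \;\leq\; C_\delta\,N^{(1+\eta)(1-3\eta)-1} \;\longrightarrow\; 0\,.
\]
Therefore $\PP_{t_1}(A-\cJ\cN\geq x_0s(t_1)) \geq 1-C_0\delta-o(1)$. Since $s(t_1)$ is of order $N^{(1-\eta)(1-3\eta)} \gg N^{1-4\eta}$ and $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{The Dense Regime} \label{sec:dense}

Theorem \ref{thm:dilute} leaves open the possibility that different parts of $\psi(t)$ reach a size of order $N$ at times that differ by a multiple of $\log N$. We must show that the early parts stay large until the late ones arrive. The dangerous term in \eqref{c1} and \eqref{c3} is $\nu$, for which the bound $\nu\leq\sm/N$ deteriorates as $\sm$ keeps growing. We show that $\nu$ in fact remains of order $q^{-2}$, and then pass to a classical limit. In this section $q$ is large and
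\[
\tau \deq t_*/20\,, \qquad T \deq (1+1/40)\,t_*\,, \qquad \tau\leq t\leq T\,.
\]

\subsection{The two-point function}

\begin{lemma} \label{lem:G}
For large $q$, the solution of
\[
G'(u) = -\int_0^uG(v)^{q-1}G(u-v)\,dv\,, \qquad G(0) = 1\,,
\]
exists for all $u\geq0$ and satisfies $0<G\leq1$ and $G(u)^q \leq 2e^{-\sqrt q\,u/3}$.
\end{lemma}

\begin{proof}
A local solution exists by contraction. Consider the largest interval on which $G = e^{-\ell}>0$ and $\ell'\leq2/\sqrt q$. There
\[
\ell'(u) = \int_0^ue^{-(q-1)\ell(v)+\ell(u)-\ell(u-v)}\,dv\,.
\]
So $\ell$ increases, and $\ell'(u) \geq k(u) \deq \int_0^ue^{-(q-1)\ell(v)}dv$. Integrating $kk' \leq \ell'e^{-(q-1)\ell}$ gives $k^2 \leq 2/(q-1)$. For $u\geq q^{-1/2}$, the upper bound on $\ell'$ gives $k(u) \geq 1/(3\sqrt q)$. Hence $q\ell(u) \geq (\sqrt q\,u-1)/3$. Splitting the integral at $v = q^{-1/4}$, we get
\[
\ell' \leq e^{2q^{-3/4}}\sqrt{2/(q-1)}+C_0e^{-q^{1/4}/5} \leq 3/(2\sqrt q)\,.
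\]
The interval is therefore all of $[0,\infty)$.
\end{proof}

We extend $G$ to an even function. Let $G_k(u)$ be the average of the matrices $\gamma_S\,\gamma_S(u)^*$ over all $S$ with $\abs S = k$.

\begin{lemma} \label{lem:conc}
For $k\leq q$ and $\abs u\leq\tau$ we have $\norm{G_k(u)-G(u)^k} \leq CN^{-1/5}$.
\end{lemma}

\begin{proof}
We may take $u\geq0$. Put $\delta_0 \deq N^{-19/40}$. From \eqref{moments} with $p=1$ and permutation symmetry, we have for $j\neq j'$
\begin{equation} \label{otoc}
\norm{\{\gamma_j(u),\gamma_{j'}\}} \leq C\delta_0\,, \qquad \sum_I\norm{b_I\gamma_j(u)}^2+\sigma^2\sum_I\norm{[h_I,\gamma_j(u)]}^2 \leq CN^{1/20}\,.
\end{equation}
Reordering the factors of $\gamma_S\gamma_S(u)^*$ thus gives $\norm{G_k-G_1^k} \leq C\delta_0$. Set $W \deq G_1(u)-G(u)$ and $d(u) \deq \norm W$. Since $\norm{G_1}_\infty\leq1$,
\begin{equation} \label{Gk}
\norm{G_k(u)-G(u)^k} \leq k\,d(u)+C\delta_0\,.
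\end{equation}

For $I\ni j$ let $\chi_{jI} \deq h_I\gamma_j$, an anti-Hermitian multiple of $\gamma_{I\setminus j}$. Then
\[
\partial_uG_1(u) = 2i\sigma\av_j\sum_{I\ni j}g_I\,\gamma_j\,\chi_{jI}(u)\,.
\]
Take the scalar product with $W$ and integrate by parts in $g_I$. By Cauchy-Schwarz and \eqref{otoc}, the terms in which the derivative falls on $W$ contribute at most $(qN^{-1}\sum_I\norm{b_IW}^2)^{1/2} \leq C\delta_0$. In the remaining terms we use $b_I\chi_{jI}(u) = i\sigma\int_0^u[h_I(v),\chi_{jI}(u)]\,dv$. Up to an error of norm $C\delta_0$,
\[
[h_I(v),\chi_{jI}(u)] = \bigl(\chi_{jI}(v)^*\chi_{jI}(u)+\chi_{jI}(u)^*\chi_{jI}(v)\bigr)\gamma_j(v)\,.
\]
By \eqref{Gk}, the average of the bracket over $I\ni j$ differs from $2G(u-v)^{q-1}$ by at most $2(q-1)d(u-v)+C\delta_0$. The resulting main term is $-\int_0^uG(u-v)^{q-1}G_1(v)\,dv$. Subtracting the equation for $G$ gives
\[
d\,d' \leq q\,d\int_0^ud(v)\,dv+\delta_1^2\,, \qquad \delta_1^2 \deq C\tau\delta_0\,.
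\]
The function $\bar d \deq (d^2+\delta_1^2)^{1/2}$ thus satisfies $\bar d' \leq q\int_0^u\bar d+\delta_1$ and $\bar d(0) = \delta_1$. Hence $d \leq \delta_1e^{\sqrt q\,\tau} \leq N^{-1/5}$.
\end{proof}

\subsection{Collective observables}
A \emph{site operator} $u_j$ is a product of at most two of $\zeta_j,\alpha_j,\alpha_j^*,\tilde\alpha_j,\tilde\alpha_j^*$. We call an operator \emph{collective} if it is a fixed polynomial in $\sm/N$ and in averages $\av_ju_j$, up to a term $O(\omega^C/N)$. By Lemma \ref{lem:comm}, the operators $\sn/N$, $a/N$, $V/N$, $K/N$ and $\nu$ are collective.

\begin{lemma} \label{lem:reorder}
If $X,X'$ are collective and $u_j$ is a site operator, then
\[
\av_j\norm{[u_j,X]\phi}^2 \leq CN^{-1}\norm{\omega^C\phi}^2\,, \qquad [X,X'] = O(N^{-1/2}\omega^C)\,.
\]
\end{lemma}

\begin{proof}
Let $\sm_j \deq \sum_{I\ni j}b_I^*b_I$ and $j\neq k$. Only a fraction $C/N$ of the pairs $I\ni j$, $I'\ni k$ intersect, and only a fraction $C/N$ of the sets $I\ni j$ contain $k$. So \eqref{twisted} and Cauchy-Schwarz give, for single factors $u_j$ and $u'_k$,
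\[
\norm{[u_j,u_k']\phi}^2 \leq CN^{-1}\ev{\phi,(1+\sm_j)(1+\sm_k)\phi}\,.
\]
Each factor is $O(\omega^{1/2})$ and changes $\sm$, $\sm_j$, $\sm_k$ by at most one. The bound therefore extends to all site operators, with an additional power of $\omega$. Now average over $j$ and $k$, using $\av_j\sm_j = q\sm/N$. The terms with $j=k$ have total weight $1/N$. This proves the first claim for $X = \av_ku'_k$. For $X = \sm/N$ it is clear, and the rest follows from the Leibniz rule.
\end{proof}

The next lemma is the key to the dense regime. Its proof uses that $\psi(t)$ is a unitary matrix whose dependence on $g$ was built up mostly during the last time interval of length $\tau$.

\begin{lemma} \label{lem:nu}
We have $\PP_t(\nu>C_0q^{-2}) \leq C\,2^{-\sqrt{\log N}}$, and the same for $\tilde\nu$.
\end{lemma}

\begin{proof}
The map $W\mapsto W^*$ exchanges $\nu$ and $\tilde\nu$ and sends $\psi(t)$ to $\pm\psi(t)$, so it suffices to treat $\nu$. A \emph{word} is a product of $\psi(t)$ with at most $\log N$ letters $\gamma_j(u)$, $0\leq u\leq\tau$, placed on either side. We call $W\in\mathscr H$ \emph{tame} if it is an integral of words against a measure of total variation at most $\exp(\log^{2/3}N)$. Then $\norm W_\infty \leq N^{o(1)}$. Below, $\delta>0$ is an absolute exponent that may decrease from line to line.

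\emph{Step 1: removing the derivatives.} By Duhamel's formula,
\[
b_I\psi(t) = i\sigma\int_0^\tau[h_I(u),\psi(t)]\,du+e^{i\tau L}b_I\psi(t-\tau)\,,
\]
and $\ev{\sm}_{t-\tau} \leq CN^{39/40}$ by \eqref{moments}. Together with \eqref{otoc} and the Leibniz rule, this shows that every word $W$ satisfies
\[
\sum_I\Bigl\lVert b_IW-i\sigma\int_0^\tau[h_I(u),W]\,du\Bigr\rVert^2 \leq CN^{39/40}\,.
\]
Define
\[
\hat\alpha_jW \deq i\sigma^2\sum_{I\ni j}\int_0^\tau\bigl(h_Ih_I(u)W-h_IWh_I(u)\bigr)\,du\,, \qquad \hat\beta_j \deq 2(\hat\alpha_j-\av_k\hat\alpha_k)\,.
\]
We regard $\beta W = (\beta_jW)_j$ as a vector with squared norm $\av_j\norm{\beta_jW}^2$, so that $\beta^*\beta = \nu$, and similarly for $\hat\beta$. By Cauchy-Schwarz, all tame $W$ satisfy
\begin{equation} \label{step1}
\norm{\beta W-\hat\beta W} \leq N^{-\delta}\,.
\end{equation}

\emph{Step 2: a Bessel inequality.} For fixed $u$, the maps $\zeta_j^uW \deq \gamma_jW\gamma_j(u)$ are commuting self-adjoint involutions of $\mathscr H$. Set $F_u \deq \av_j\zeta_j^u$ and $k \deq \lfloor q/4\rfloor$. We claim that, whenever $\norm W_\infty\leq N^{o(1)}$,
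\begin{equation} \label{bessel}
\mathcal I \deq \int_0^\tau\norm{F_u^kW}^2\,du \;\leq\; C_0q^{-1/2}\norm W^2+N^{-\delta}\,.
\end{equation}
Let $\phi_u \deq F_u^kW$, so that $\norm{\phi_u}_\infty\leq\norm W_\infty$. Up to an error $C\norm W/N$, $\phi_u$ is the average of $\gamma_SW\gamma_S(u)^*$ over $\abs S=k$. Hence
\[
\mathcal I \leq \norm W\Bigl(\av_S\Bigl\lVert\int_0^\tau\phi_u\gamma_S(u)\,du\Bigr\rVert^2\Bigr)^{1/2}+N^{-\delta}\,.
\]
Expand the square and apply Lemma \ref{lem:conc}. The average is at most
\[
\iint G(u-v)^k\norm{\phi_u}\norm{\phi_v}\,du\,dv+N^{-\delta} \leq C_0q^{-1/2}\,\mathcal I+N^{-\delta}\,,
\]
by Lemma \ref{lem:G}. This proves \eqref{bessel}.

\emph{Step 3: a bound on $\hat\beta$.} We show that all tame $W$ satisfy
\begin{equation} \label{step3}
\norm{\hat\beta W} \leq C_0q^{-1}\norm W+N^{-\delta}\,.
\end{equation}
Since $\norm{\hat\beta W}^2$ is a variance over $j$, we may subtract from $\hat\alpha_jW$ any vector that does not depend on $j$.

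By Lemma \ref{lem:conc}, the first term of $\hat\alpha_jW$ is $\frac i4\int_0^\tau G(u)^{q-1}\gamma_j\gamma_j(u)W\,du$, up to an error $N^{-\delta}$. The same lemma gives
\[
\av_j\norm{(\gamma_j\gamma_j(u)-G(u))W}^2 \leq (1-G(u)^2)\norm W^2+N^{-\delta}\,.
\]
Moreover $\int G^{q-1}\sqrt{1-G^2} \leq C_0q^{-1/2}\int G^{q/2} \leq C_0/q$. So the first term obeys \eqref{step3}.

For the second term, note that $h_IWh_I(u) = \prod_{j\in I}\zeta_j^u\,W$. Up to an error $N^{-\delta}$ and a vector independent of $j$, this term is $-iW_j/4$, where
\[
W_j \deq \int_0^\tau(\zeta_j^u-F_u)F_u^{q-1}W\,du\,.
\]
We have $\norm{W_j}^2 = \int_0^\tau\ev{F_u^kW_j,(\zeta_j^u-F_u)F_u^{q-1-k}W}\,du$, and
\[
\av_j(\zeta_j^u-F_u)^2F_u^{2(q-1-k)} = (1-F_u^2)F_u^{2(q-1-k)} \leq 2q^{-1}F_u^{2k}\,.
\]
Apply Cauchy-Schwarz in $u$ and $j$, and then \eqref{bessel} to both $W_j$ and $W$. For $\varrho^2 \deq \av_j\norm{W_j}^2$ this yields
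\[
\varrho^4 \leq \bigl(C_0q^{-1/2}\varrho^2+N^{-\delta}\bigr)\bigl(C_0q^{-3/2}\norm W^2+N^{-\delta}\bigr)\,,
\]
and \eqref{step3} follows.

\emph{Step 4: moments.} Let $n \deq \lfloor\sqrt{\log N}\rfloor$, and note that $(\log N)^{Cn} = N^{o(1)}$. The operator $\hat\beta_j$ adds $2q$ letters to a word and multiplies the total variation by at most $2\tau$. So the components of $\hat\beta^r\psi(t)$ are tame for $r\leq n$.

Let $\Pi_r$ be the projection onto $\sm\leq N\log^3N-r$. Then $\Pi_{r+1}\beta = \beta\Pi_r$, and $\norm{\beta\Pi_r}^2\leq\log^3N$ because $N\nu\leq\sm$ holds on all of $\mathscr H$. Iterating \eqref{step1} and \eqref{step3} we get
\[
\norm{\beta^n\Pi_0\psi(t)} \leq \norm{\Pi_n\hat\beta^n\psi(t)}+N^{-\delta} \leq (C_0/q)^n+N^{-\delta}\,.
\]
By Lemma \ref{lem:reorder}, $\norm{(\nu\beta-\beta\nu)\Pi_0} \leq N^{-1/2+o(1)}$ on $\mathscr K$. Commuting at most $n^2$ times, we see that $\beta^{*n}\beta^n\Pi_0$ and $\nu^n\Pi_0$ differ by at most $N^{-1/2+o(1)}$. Hence $\ev{\nu^n\Pi_0}_t \leq 2(C_0/q)^{2n}$. Finally $\ev{1-\Pi_0}_t\leq e^{-N}$ by \eqref{moments}, and the claim follows from Markov's inequality.
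\end{proof}

\subsection{The classical limit}
Set $Y_l \deq \sqrt8\,q^{3/2}N^{-1}\im a$ and $Y_r \deq -\sqrt8\,q^{3/2}N^{-1}\im\tilde a$. Our four observables $X = (F,M,Y,Z)$ are
\[
F \deq 1-\frac{2\sn}N\,, \qquad M \deq \frac{q^2\sm}N\,, \qquad Y \deq Y_l+Y_r = \sqrt2\,q^{3/2}\frac AN\,, \qquad Z \deq Y_l-Y_r\,.
\]
They satisfy
\begin{equation} \label{heis}
\begin{aligned}
\dot M/\cJ &= Y\,, &\qquad \dot Y/\cJ &\simeq 2(1-F^q)-\tfrac12(Y^2+Z^2)-2q(\nu+\tilde\nu)\,,
\\
\dot F/\cJ &\simeq -q^{-1}\{F,Y\}+\mathcal E/\cJ\,, & \dot Z/\cJ &\simeq -\tfrac12\{Y,Z\}-2q(\nu-\tilde\nu)\,.
\end{aligned}
\end{equation}
Here $\simeq$ means equality up to a collective operator $\mathcal R$ with $\norm{\mathcal R\psi(t)} \leq N^{-1+o(1)}$, and
\[
\mathcal E \deq 2\re\av_j i(\zeta_j-F)(\beta_j-\tilde\beta_j)\,.
\]
The equations for $Y$ and $Z$ follow from \eqref{c1} and \eqref{c3}, because $2qV/N = 1-F^q+O(1/N)$ and $a^*a = (\re a)^2+(\im a)^2+O(N\omega)$. The term $(\re a)^2$ goes into $\mathcal R$, since $2\re a$ is multiplication by $H$ and $\norm{H^2\psi(t)} = \norm{H^2}\leq CN$. The equation for $F$ follows from $\dot F = 4\re\av_ji\zeta_j(\alpha_j-\tilde\alpha_j)$ and $2L_- = L+iA$. As $\av_j(\zeta_j-F)^2 = 1-F^2$, we have for every $\rho>0$
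\begin{equation} \label{Ebound}
\pm\mathcal E \leq 2\rho\,(1-F^2)+(\nu+\tilde\nu)/\rho\,.
\end{equation}

We turn $X$ into a classical random vector by an approximate joint measurement, as in \cite{AK}. Let $U_k \deq e^{-ik\cdot X}$ for $k\in\R^4$. Choose a smooth function $\varphi$, supported in the unit ball of $\R^4$, with $L^2$-norm one. Define
\[
\Psi_t(x) \deq \frac{N^{-1/4}}{(2\pi)^2}\int e^{ik\cdot x}\,\varphi(N^{-1/8}k)\,U_k\psi(t)\,dk\,, \qquad x = (f,m,y,z)\in\R^4\,.
\]
By Plancherel's theorem, $\norm{\Psi_t(x)}^2dx$ is a probability measure. We denote it by $\mathbf P_t$, and its expectation by $\mathbf E_t$. For $m>0$ we abbreviate
\[
\mu \deq \frac m{1+m}\,, \qquad \kappa \deq 1-f^q\,.
\]
A vector $v = (v_f,v_m,v_y,v_z)$ is called an \emph{admissible velocity} at $x$ if
\begin{gather}
v_m = y\,, \qquad \bigl\lvert v_y-2\kappa+\tfrac12(y^2+z^2)\bigr\rvert \leq C_0\mu/q\,, \qquad \abs{v_z+yz} \leq C_0\mu/q\,, \label{adm1}
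\\
\cJ\,\bigl\lvert v_f+2yf/q\bigr\rvert \leq 2\rho(1-f^2)+C_0\mu/(\rho q^2) \qquad \text{for } \rho = q^{-1/2} \text{ and } \rho = q^{-1}\,. \label{adm2}
\end{gather}
The following Egorov-type statement says that $\mathbf P_t$ is transported with admissible velocities.

\begin{lemma} \label{lem:egorov}
\emph{(i)} Fix $e\in\R^4$. Uniformly in $b\in\R$ and $t$,
\[
\mathbf P_t(e\cdot x\geq b+N^{-1/10})-o(1) \;\leq\; \PP_t(e\cdot X\geq b) \;\leq\; \mathbf P_t(e\cdot x\geq b-N^{-1/10})+o(1)\,.
\]
\emph{(ii)} Let $\Phi_t(x)\in[0,1]$ be Lipschitz and supported in $\{m>0,\ \mu\geq N^{-1/10},\ \abs f\leq1\}$, with $\abs{\nabla\Phi_t}\leq C/\mu$. Suppose that $\cJ^{-1}\partial_t\Phi_t+v\cdot\nabla\Phi_t \geq 0$ for all admissible $v$. Then $\frac d{dt}\mathbf E_t\Phi_t \geq -\log^{-2}N$.
\end{lemma}

\begin{proof}
For fixed $r$ we have $[\omega^r,X_i] = O(\omega^r/N)$, so $\omega^rU_k\omega^{-r}$ is bounded for $\abs k\leq N$. Also $\norm{\omega^r\psi(t)}\leq\log^CN$ by \eqref{moments}. Lemma \ref{lem:reorder} and Duhamel's formula therefore show that commuting a collective operator through $U_k$ costs $\abs kN^{-1/2+o(1)}$ on all vectors that occur below. We apply this to
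\[
i\partial_{k_i}U_k = \int_0^1U_{uk}X_iU_{(1-u)k}\,du\,, \qquad i[U_k,L] = -i\int_0^1U_{uk}\,(k\cdot\dot X)\,U_{(1-u)k}\,du\,.
\]
With norms and errors taken in $L^2(\R^4;\mathscr H)$, we obtain for any collective $\mathcal R$
\begin{gather}
\norm{(X_i-x_i)\Psi_t} \leq CN^{-1/8}\,, \qquad \norm{\mathcal R\Psi_t} \leq \norm{\mathcal R\psi(t)}+N^{-3/8+o(1)}\,, \label{pointer1}
\\
\partial_t\Psi_t = iL\Psi_t-\sum_i\dot X_i\,\partial_{x_i}\Psi_t+O(N^{-1/4+o(1)})\,. \label{pointer2}
\end{gather}

By \eqref{pointer1} and the spectral theorem, $\norm{(e^{ik\cdot x}-e^{ik\cdot X})\Psi_t} \leq C\abs kN^{-1/8}$. Commuting $e^{ik\cdot X}$ through the unitary in the definition of $\Psi_t$ gives
\[
\bigl\lvert\mathbf E_te^{ik\cdot x}-\ev{e^{ik\cdot X}}_t\bigr\rvert \leq C\abs kN^{-1/8}\,,
\]
a bound which is trivial for $\abs k>N$. Since $\arctan x = \int_0^\infty e^{-u}\sin(ux)\,du/u$, the expectations of $\arctan(N^{1/9}(e\cdot x-b'))$ and $\arctan(N^{1/9}(e\cdot X-b'))$ differ by $o(1)$. Taking $b' = b\pm N^{-1/10}/2$ proves (i).

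For (ii), write $[\mathcal O] \deq \ev{\Psi_t(x),\mathcal O\Psi_t(x)}/\norm{\Psi_t(x)}^2$. From \eqref{pointer2} and an integration by parts,
\[
\frac d{dt}\mathbf E_t\Phi_t = \mathbf E_t\bigl(\partial_t\Phi_t+[\dot X]\cdot\nabla\Phi_t\bigr)+O(N^{-1/4+o(1)})\,.
\]
Insert \eqref{heis} and \eqref{Ebound}. By \eqref{pointer1}, on the support of $\Phi_t$ we may drop the remainders and replace $X$ by $x$. The error in $L^1(\mathbf P_t)$ is $N^{-1/8+o(1)}$, which is negligible because $\abs{\nabla\Phi_t}\leq CN^{1/10}$.

It remains to replace $[\nu]$ and $[\tilde\nu]$ by quantities bounded by $C_0\mu/q^2$. Where $m\leq1$, we use $\nu\leq M/q^2$ and \eqref{pointer1}. Where $m>1$, we have $\mu\geq1/2$ and $\abs{\nabla\Phi_t}\leq C$. Let $\nu_0 = C_0q^{-2}$ be the threshold of Lemma \ref{lem:nu}. Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Then $\nu \leq 2\nu_0+\nu\chi(\nu/\nu_0)$. As $\nu$ commutes with $\omega$, the Fourier representation of $\chi$ shows that the second bound in \eqref{pointer1} also holds for $\mathcal R = \chi(\nu/\nu_0)$. By Lemma \ref{lem:nu},
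\[
\mathbf E_t[\nu\chi(\nu/\nu_0)] \leq \norm{\nu\Psi_t}\,\norm{\chi(\nu/\nu_0)\Psi_t} \leq 2^{-\sqrt{\log N}/2}\log^CN\,.
\]
The same holds for $\tilde\nu$. Thus $[\dot X]/\cJ$ may be replaced by an admissible velocity at a total cost $o(\log^{-2}N)$.
\end{proof}

\subsection{Dynamics in the dense regime}
We come to our main result. Recall that $t_* = (2\cJ)^{-1}\log N$.

\begin{theorem} \label{thm:main}
There is an absolute constant $C_0$ such that the following holds. For every $0<\epsilon<1/40$ there is a $q_0$ such that, for each even $q\geq q_0$ and each fixed nonempty set $S_0$, the size of $\gamma_{S_0}(t)$ satisfies
\begin{equation} \label{early}
\ev{\sn}_t \leq CN^{1-\epsilon} \qquad \text{for } 0\leq t\leq(1-\epsilon)t_*\,,
\end{equation}
and
\begin{equation} \label{late}
\lim_{N\to\infty}\PP_t\Bigl(\Bigl\lvert\frac{\sn}N-\frac12\Bigr\rvert\leq\frac{C_0}{\sqrt q}\Bigr) = 1\,, \qquad \text{uniformly for } (1+\epsilon)t_*\leq t\leq\tfrac{41}{40}\,t_*\,.
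\end{equation}
\end{theorem}

\begin{proof}
The bound \eqref{early} is contained in \eqref{moments}. For \eqref{late}, let $\eta \deq \epsilon/400$ and let $t_1$ be as in Theorem \ref{thm:dilute}. For $t\geq t_1$ define
\[
\underline\mu(t) \deq \min\bigl\{\tfrac14,\ N^{-5\eta}e^{\cJ(t-t_1)/40}\bigr\}\,, \qquad \overline f(t) \deq \max\bigl\{C_1q^{-1/2},\ e^{-\cJ(t-t_2)_+/(40q)}\bigr\}\,.
\]
Here $t_2 \leq t_1+400\eta t_*$ is the time at which $\underline\mu$ reaches $1/4$, and $C_1$ is an absolute constant to be chosen. With $\chi$ as above, set $\Phi_t \deq \prod_{i=1}^5\chi(r_i)$ for $m>0$ and $\Phi_t \deq 0$ otherwise, where
\[
r_1 = \frac\mu{\underline\mu}\,, \qquad r_2 = \frac{4\kappa}\mu\,, \qquad r_3 = \frac{10y}\mu\,, \qquad r_4 = 3-\frac{20z^2}\mu\,, \qquad r_5 = 3-\frac{f^2}{\overline f{}^2}\,.
\]
On the support of $\Phi_t$ we have
\[
\mu\geq\underline\mu\,, \qquad \kappa\geq\mu/4\,, \qquad y\geq\mu/10\,, \qquad z^2\leq\mu/10\,, \qquad \abs f<1\,, \qquad \abs{\nabla\Phi_t}\leq C/\mu\,.
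\]

\emph{The region is trapping.} Let a prime denote $\cJ^{-1}\partial_t+v\cdot\nabla$, with $v$ admissible. Then $\mu' = (1-\mu)^2y$, so $(1-\mu)^2\mu/10 \leq \mu' \leq y$ on the support. We check that, for large $q$, $r_i'\geq0$ at every point of the support where $r_i\leq2$.
\begin{enumerate}
\item If $r_1\leq2$ then $\mu\leq1/2$, and $\mu'/\mu \geq 1/40 \geq \underline\mu'/\underline\mu$.
\item If $r_2\leq2$ then $\kappa\leq\mu/2\leq1/2$. We use \eqref{adm2} with $\rho = q^{-1/2}$ and the inequality $(1-f^2)f^{q-2}\leq2\kappa/q$. They give
\[
\kappa' \geq 2(1-\kappa)y-C_0\mu/q \geq y/2 \geq \kappa\mu'/\mu\,.
\]
\item If $r_3\leq2$ then $y\leq\mu/5$, and
\[
y' \geq \mu/2-\mu/50-\mu/20-C_0\mu/q \geq \mu/25 \geq y\mu'/\mu\,.
\]
\item If $r_4\leq2$ then $z^2\geq\mu/20$. Since $2y+\mu'/\mu\geq1/10$,
\[
(z^2)'-z^2\mu'/\mu \leq -z^2/10+C_0\mu/q \leq 0\,.
\]
\item If $r_5\leq2$ then $\overline f\leq\abs f<1$. So $t>t_2$, and $y\geq1/40$. By \eqref{adm2} with $\rho = 1/q$,
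\[
\frac{f'}f \leq -\frac1{20q}+\frac{C_0q^{-3/2}}{\abs f} \leq -\frac1{40q} \leq \frac{\overline f{}'}{\overline f}\,,
\]
provided that $C_1\geq40C_0$.
\end{enumerate}
Hence $\Phi_t'\geq0$. By Lemma \ref{lem:egorov}(ii), $\mathbf E_t\Phi_t \geq \mathbf E_{t_1}\Phi_{t_1}-o(1)$ for $t_1\leq t\leq T$.

\emph{The system starts in the region.} At time $t_1$, each of the following has $\PP_{t_1}$-probability tending to one:
\begin{gather*}
Y-M\geq N^{-4\eta}\,, \qquad Y-3M\leq C/N\,, \qquad M\leq N^{-2\eta}\,,
\\
\abs{q(1-F)-(2-4/q)M}\leq N^{-5\eta}\,, \qquad Z^2\leq N^{-5\eta}\,.
\end{gather*}
The first is Theorem \ref{thm:dilute}. The second follows from \eqref{c2}, which gives $A\leq2\sqrt q\,(\sm+p)$. The others follow from Markov's inequality and \eqref{moments}, which gives $\ev M_{t_1}\leq CN^{-3\eta}$ and $\ev Q_{t_1}\leq CN^{1-6\eta}$. Here we use that the fourth expression is $2q\abs{p-D}/N$ and that $Z^2\leq C(E+\omega)/N$.

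Each statement concerns a linear combination of the $X_i$. By Lemma \ref{lem:egorov}(i) it transfers to $x$, with an error $N^{-1/10}$. So, with $\mathbf P_{t_1}$-probability tending to one,
\[
\tfrac13N^{-4\eta}\leq m = o(1)\,, \qquad y\geq m\,, \qquad \kappa\geq m\,, \qquad z^2 = o(m)\,.
\]
At such points $\Phi_{t_1}=1$. Thus $\mathbf E_t\Phi_t\to1$, uniformly for $t_1\leq t\leq T$.

Finally, if $t\geq(1+\epsilon)t_*$ then $t-t_2\geq3\eta t_*$, so that $\overline f(t) = C_1q^{-1/2}$ for large $N$. Hence $\abs f\leq\sqrt2\,C_1q^{-1/2}$ with $\mathbf P_t$-probability tending to one. Lemma \ref{lem:egorov}(i) transfers this to $F = 1-2\sn/N$.
\end{proof}

\begin{remarks*}
1. By Markov's inequality, \eqref{late} also holds for the size distribution of a single realization of $H$, in probability.

2. By permutation symmetry, the out-of-time-order correlator $\E\tr(\gamma_1(t)\gamma_2\gamma_1(t)\gamma_2)$ equals $-\ev F_t+O(1/N)$ for $S_0=\{1\}$. It is therefore $-1+o(1)$ at time $(1-\epsilon)t_*$, and at most $2C_0q^{-1/2}+o(1)$ in modulus at time $(1+\epsilon)t_*$.

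3. Let $0<c<1/2-C_0q^{-1/2}$. The first time at which the mean size reaches $cN$ lies between $(1-\epsilon)t_*$ and $(1+\epsilon)t_*$ for large $N$. This is the upper bound on the operator scrambling time that complements the lower bound of \cite{Lucas}.
\end{remarks*}

\subsection{Recovery of a message}
We close with the thought experiment of \cite{HP}; the link with operator growth is explained in \cite{HQRY}. An even number of Majorana operators generates a full matrix algebra, and so defines a tensor factor of $\C^{2^{N/2}}$. Let the \emph{message} be the $k$ qubits defined by $\gamma_1,\dots,\gamma_{2k}$. At time zero the message is maximally entangled with a reference system, and the rest of the system is maximally entangled with a memory. The system then evolves with $H$.

At time $t$ we factorize its Hilbert space as $\mathscr H_{\mathrm{in}}\otimes\mathscr H_{\mathrm{out}}$, where $\mathscr H_{\mathrm{in}}$ is defined by $\gamma_1,\dots,\gamma_{N-2l}$ and $\mathscr H_{\mathrm{out}}$ consists of the remaining $l$ qubits. A decoder, which may depend on $H$, acts on $\mathscr H_{\mathrm{out}}$ and the memory. Let $\mathcal F(t)$ be the best entanglement fidelity with which it can reproduce the message.

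\begin{theorem} \label{thm:mirror}
Let $\epsilon$ and $q$ be as in Theorem \ref{thm:main}, and fix $k$ and $l$. Then, uniformly for $(1+\epsilon)t_*\leq t\leq\frac{41}{40}t_*$,
\[
\E\,\mathcal F(t) \;\geq\; 1-2^k\Bigl(\frac12+\frac{C_0}{\sqrt q}\Bigr)^l-o(1)\,.
\]
\end{theorem}

\begin{proof}
Let $\Pi$ be the projection onto the monomials that contain none of the last $2l$ fermions. With respect to the normalized trace, the joint state of the reference and $\mathscr H_{\mathrm{in}}$ has the density
\[
\sum_{S\subset\{1,\dots,2k\}}\overline{\gamma_S}\otimes\Pi\gamma_S(-t)\,.
\]
Let $\Delta$ be its distance in trace norm from the maximally mixed state. By Cauchy-Schwarz, $\E\Delta^2 \leq \sum_{S\neq\emptyset}\norm{\Pi\gamma_S(-t)}^2$. The fermions outside the message are exchangeable. Hence Theorem \ref{thm:main} with $S_0 = S$ gives
\[
\norm{\Pi\gamma_S(-t)}^2 \leq \ev{(1-\sn/N)^{2l}}_t+o(1) \leq \bigl(\tfrac12+C_0q^{-1/2}\bigr)^{2l}+o(1)\,.
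\]
Thus $\E\Delta \leq 2^k(\frac12+C_0q^{-1/2})^l+o(1)$.

The total state is pure. Uhlmann's theorem \cite{Uhlmann} states that the fidelity of two states is the largest squared overlap of their purifications. It provides an isometry on $\mathscr H_{\mathrm{out}}$ and the memory that restores the entanglement with the reference, with fidelity at least $(1-\Delta/2)^2\geq1-\Delta$.
\end{proof}

For a Haar-distributed unitary, the same argument gives the error $2^{k-l}$. After a time of order $\log N$, the evolution generated by \eqref{H} therefore achieves the same bound with only a factor $1+O(q^{-1/2})$ more output qubits.

\end{document}
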